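\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\mathbf X}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\jX}{\langle X\rangle}
\allowdisplaybreaks

\title{Soliton resolution and condensate formation\\ for the many-body Bose dynamics}
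\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behavior of $N$ bosons in $\R^3$ with mean field interaction, for arbitrary initial states. The pair potential is central. It is the sum of a fixed potential, for instance the Newtonian one, and a generic central Schwartz function, which can be arbitrarily small. We show that every solution approaches in norm a superposition of escaping clusters whose excitation energies are bounded independently of $N$. As $t\to\infty$ and then $N\to\infty$, the gas resolves into radiation and condensates in ground states of the Hartree functional. No condensation, symmetry in space or smallness is assumed initially. The main step is a spectral theorem: for generic central forces, no bound state has enough energy to emit three particles. We prove it with a Fermi golden rule of high order, which we evaluate using the rigidity theory of frameworks.
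\end{abstract}

\section{Introduction}

The state of $N$ identical bosons is a normalized function $\Psi$ in $L^2_{\rm sym}(\R^{3N})$, the space of square integrable functions that are invariant under permutations of $x_1,\dots,x_N\in\R^3$. We study the Schr\"odinger equation $i\partial_t\Psi_t=H^N\Psi_t$ with
\begin{equation}\label{HN}
H^N=\sum_{i=1}^N-\Delta_i+\lambda_N\sum_{i<j}v(x_i-x_j),\qquad \lambda_N=\frac1{N-1}.
\end{equation}
There is no external field, so \eqref{HN} describes a gas that has been released from its trap. We are mainly interested in interactions that can bind, such as the gravitational attraction $v(x)=-1/|x|$. The question is what such a gas eventually becomes.

On bounded time intervals the dynamics is well understood. A condensate $\varphi_0^{\otimes N}$ remains a condensate for large $N$, and its wave function solves the Hartree equation
\begin{equation}\label{Hartree}
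i\partial_t\varphi_t=-\Delta\varphi_t+(v*|\varphi_t|^2)\varphi_t ,
\end{equation}
see, e.g., \cite{Hepp,EY,RS,Pickl}. The fluctuations follow Bogoliubov theory \cite{LNS}. Mitrouskas, Petrat and Pickl \cite{MPP} obtained the rate $N^{-1}$ for the reduced density and $N^{-1/2}$ for the Bogoliubov approximation in norm, for a class of potentials containing $\pm1/|x|$. Corrections to all orders were derived in \cite{BPPS}. The constants in these estimates grow at least exponentially in $t$. A linear growth was recently obtained for certain low energy states \cite{BBM}. Bounds that are uniform in time are known when the Hartree solution disperses \cite{DL,NRS,BDFGL}. All these works start from a condensate, and none of them describes the final state of a gas that does not disperse.

Physics offers a prediction for this final state. A self-bound cloud should get rid of its excess energy by emitting particles, until only its ground state is left. This is called evaporative cooling for helium clusters \cite{BS} and gravitational cooling for boson stars \cite{SeSu}. Its counterpart for nonlinear equations like \eqref{Hartree} is the soliton resolution conjecture, according to which solutions split into solitary waves and radiation. The conjecture has been proved for some integrable equations and for some critical equations with symmetry, e.g., \cite{GGM,DKM}. For general data of non-integrable Schr\"odinger equations, weaker decompositions are known \cite{Tao,Jia}. The formation of a condensate has recently been studied for trapped bosons that lose energy to a photon field \cite{CM}. In \eqref{HN} there is no such reservoir.

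In this work we prove the prediction for the many-body dynamics. We allow a generic central perturbation of the pair potential, and we show
\begin{enumerate}
\item in Theorem \ref{thm:spec} that no bound state of $n$ particles lies above the ground state energy of $n-3$ particles,
\item in Theorem \ref{thm:norm} that every $\Psi_t$ approaches in norm a superposition of escaping clusters with excitation energies of order one,
\item in Theorem \ref{thm:sol} that for large $N$ this final state consists of radiation and of condensates in minimizers of the Hartree energy.
\end{enumerate}
The results hold for all initial states. In particular, condensates in the Hartree ground state form from every state whose energy per particle is negative (Corollary \ref{cor}).

Items 2 and 3 are deduced from item 1 by means of asymptotic completeness \cite{SS,Graf,Der} and the static mean field theory of Lewin, Nam and Rougerie \cite{LNR}. Asymptotic completeness alone reduces the dynamics to bound states of clusters, but it does not say which bound states exist. The continuous spectrum of a cluster begins at a distance of order one from its ground state energy, whereas typical excitation energies are of order $N$. One therefore has to exclude embedded eigenvalues. Agmon, Herbst and Skibsted \cite{AHS} showed that non-threshold embedded eigenvalues are generically absent in the generalized $N$-body problem, where potentials depending on many particles are available as perturbations; see also \cite{FMS}. We follow their strategy of combining Mourre theory, a golden rule and Baire's theorem. However, we can vary only one function of one real variable, and the rotation symmetry cannot be broken.

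Our way around this is to go to order $n(n-1)/2$ in perturbation theory. We use one rapidly oscillating radial potential for each distance in a given configuration $Y$ of $n$ points. The frequencies form an \emph{equilibrium stress} of $Y$ in the sense of rigidity theory \cite{Con}. Then the oscillations cancel only if all the potentials act together and the particles form a copy of $Y$. In effect, central pair potentials imitate an $n$-body potential concentrated on the shape $Y$. This is reminiscent of Kapitza's averaging and of the perturbative gadgets of quantum information theory \cite{JF}. The resulting condition on the eigenfunction involves an average over rotations. We refute it by constructing generalized eigenfunctions with prescribed angular dependence.

\section{Main results}

We denote by $\cV$ the Fr\'echet space of real radial Schwartz functions on $\R^3$. Throughout we impose the following.

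\medskip
\noindent\textbf{Assumptions A.1.}
\begin{enumerate}
\item The function $v_0$ is real, radial and smooth on $\R^3\setminus\{0\}$, and for all multi-indices $\nu$,
\begin{equation}\label{symbol}
|\partial^\nu v_0(x)|\le C_\nu|x|^{-1-|\nu|}.
\end{equation}
\item The pair potential is $v=v_0+w$ with $w\in\cV$.
\end{enumerate}
Examples for $v_0$ are Coulomb and Yukawa potentials of either sign, and $v_0=0$. We regard $v_0$ as fixed. Note that $v$ also satisfies \eqref{symbol}.

\begin{definition}\label{def:generic}
A statement holds for \emph{generic} $w$ if the set of $w\in\cV$ for which it fails is meagre, and if it holds almost surely for every random series $w=\sum_j\xi_jw_j$ of the following kind. The $w_j\in\cV$ span a dense subspace, the $\xi_j$ are independent real random variables with densities, and the series converges almost surely in $\cV$.
\end{definition}

\noindent\textbf{Notation.} Scalar products are antilinear in the first entry. The letters $c$ and $C$ stand for positive constants that may change from line to line. We write $(n)_k=n(n-1)\cdots(n-k+1)$. The space of smooth functions that are bounded together with all derivatives is $C_b^\infty$.

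\subsection{Bound states}

For $n\ge1$ and $\lambda>0$ we separate the center of mass and set
\[
H_n=-\Delta+\lambda\sum_{1\le i<j\le n}v(x_i-x_j)\quad\text{on }L^2(\bX),\qquad \bX=\Big\{X\in\R^{3n}:\sum_ix_i=0\Big\}.
\]
Let $E_n$ be the bottom of its spectrum, which is not changed by restricting to symmetric functions. Let $\cB_n$ be the closed span of the symmetric eigenfunctions of $H_n$, with $\cB_1=\mathbb C$.

\begin{theorem}\label{thm:spec}
Let $n\ge5$ and $\lambda>0$. For generic $w$, every eigenvalue $E$ of $H_n$ with a symmetric eigenfunction satisfies $E\le E_{n-3}$.
\end{theorem}

\begin{remark}
For central forces, selection rules can protect embedded eigenvalues. A function that is invariant under rotations and odd under reflections vanishes on all planar configurations. Such a state cannot decay into fewer than four spherical fragments. This explains the index $n-3$.
\end{remark}

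From now on in this section $\lambda=\lambda_N$. We fix $w$ such that the conclusion of Theorem \ref{thm:spec} holds for all $N$ and all $5\le n\le N$. Since these are countably many conditions, this is the case for generic $w$.

\subsection{Norm asymptotics of $\Psi_t$}

Let $a$ be a partition of $\{1,\dots,N\}$ into clusters $I$ of sizes $n_I$. Then $L^2(\R^{3N})$ is the tensor product of the internal spaces of the clusters and the space $L^2(\R^{3|a|})$ of their centers of mass. Let $H^a$ be the sum of the internal Hamiltonians $H_{n_I}$. Let $U_a(t)$ be the free evolution of the centers of mass, modified by Dollard's phase if $v$ has a long-range tail. We put $C_v=-\inf\sigma(-\Delta+v)$.

\begin{theorem}\label{thm:norm}
For every normalized $\Psi\in L^2_{\rm sym}(\R^{3N})$ there are vectors $\Psi_a\in\bigotimes_{I\in a}\cB_{n_I}\otimes L^2(\R^{3|a|})$ with $\sum_a\|\Psi_a\|^2=1$ and
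\begin{equation}\label{AC}
\lim_{t\to\infty}\Big\|e^{-itH^N}\Psi-\sum_ae^{-itH^a}U_a(t)\Psi_a\Big\|=0 .
\end{equation}
For all $5\le n\le N$,
\begin{equation}\label{cold}
0\le H_n-E_n\le3C_v\quad\text{on }\cB_n .
\end{equation}
\end{theorem}

\begin{remark}
Formula \eqref{AC} is asymptotic completeness, and the new statement is \eqref{cold}. Whatever its initial energy, a macroscopic cluster ends up with a total excitation energy of order one. This is the energy scale of Bogoliubov theory.
\end{remark}

\subsection{Soliton resolution}

The Hartree energy and its infimum at mass $m$ are
\[
\cE(u)=\|\nabla u\|^2+\frac12\iint v(x-y)|u(x)|^2|u(y)|^2dxdy,\qquad e(m)=\inf_{\|u\|^2=m}\cE(u)\le0 .
\]
Let $\cM_m$ be the set of minimizers, which may be empty. A \emph{ground state soliton} is a function $Q=e^{i\xi\cdot x}Q_0$ with $\xi\in\R^3$ and $Q_0\in\cM_m$ for some $0<m\le1$.

The centers of mass of the clusters spread out, so the usual reduced densities of $\Psi_t$ tend weakly to zero. We therefore look at the gas from the position of one of its particles, as is done with Palm measures in probability theory.

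\begin{definition}
For $\Psi\in L^2_{\rm sym}(\R^{3N})$ and $z\in\R^3$ let $\Theta_z(x_2,\dots,x_N)=\Psi(z,z+x_2,\dots,z+x_N)$. Let $\gamma^{(k)}_{\Theta_z}$ be its $k$-particle reduced density, normalized to have trace $\|\Theta_z\|^2$. For $u\in L^2(\R^3)$ let $u_z=u(z+\cdot)$. We set
\[
\Gamma_\Psi^{(k)}=\int\gamma^{(k)}_{\Theta_z}\,dz,\qquad
\Gamma^{(k)}[u]=\int|u(z)|^2\,|u_z^{\otimes k}\rangle\langle u_z^{\otimes k}|\,dz ,
\]
with $\Gamma_\Psi^{(k)}=0$ for $k\ge N$. We write $\Gamma_\Psi$ and $\Gamma[u]$ for the sequences indexed by $k\ge1$.
\end{definition}

Sequences of non-negative operators of trace at most one form a compact convex set in the weak-$*$ topology. We metrize it by
\[
d(\Gamma,\Gamma')=\sum_l2^{-l}\big|\Tr A_l(\Gamma^{(k_l)}-\Gamma'^{(k_l)})\big| .
\]
Here the $A_l=|f_l\rangle\langle g_l|$ are formed from unit vectors in $C_c^\infty(\R^{3k_l})$, and all pairs from a countable dense set occur for every $k$.

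For a condensate, $\Gamma_{\varphi^{\otimes N}}^{(k)}=\Gamma^{(k)}[\varphi]$ if $k<N$. If $\varphi$ is a sum of profiles $Q_j$ that move apart and of a wave that spreads out, then $\Gamma[\varphi]$ tends to $\sum_j\Gamma[Q_j]$. The states that consist of ground state solitons and radiation are thus described by the following set.

\begin{definition}
Let $\cR$ be the closed convex hull of all finite sums $\sum_j\Gamma[Q_j]$, the empty sum included, in which the $Q_j$ are ground state solitons with $\sum_j\|Q_j\|^2\le1$.
\end{definition}

\begin{theorem}\label{thm:sol}
Let $v$ satisfy Assumptions A.1 with generic $w$. Then
\[
\lim_{N\to\infty}\ \sup_{\Psi}\ \limsup_{t\to\infty}\ \dist\big(\Gamma_{e^{-itH^N}\Psi},\,\cR\big)=0,
\]
where the supremum is over all normalized $\Psi\in L^2_{\rm sym}(\R^{3N})$.
\end{theorem}

The convex hull allows for the number, the masses and the velocities of the solitons to be random. By Lemma \ref{lem:mf} below, a cluster with $n\approx mN$ particles and $e(m)<0$ is completely condensed. The next statement shows that solitons do form, and that no other stationary state of \eqref{Hartree} survives.

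\begin{corollary}\label{cor}
Let $\Psi^N\in L^2_{\rm sym}(\R^{3N})$ be normalized and $\Psi^N_t=e^{-itH^N}\Psi^N$.
\begin{enumerate}
\item Suppose $\langle\Psi^N,H^N\Psi^N\rangle\le-\eta N$ with $\eta>0$. There are times $T_N$ such that, for all $t_N\ge T_N$, every limit point $\Gamma$ of $\Gamma_{\Psi^N_{t_N}}$ belongs to $\cR$ and satisfies $\Tr\Gamma^{(1)}\ge c\eta^2$. The constant $c$ depends only on $v$.
\item If $\|\varphi\|=1$ and $\varphi$ is not a ground state soliton, then
\[
\liminf_{N\to\infty}\ \liminf_{t\to\infty}\ d(\Gamma_{\Psi^N_t},\Gamma[\varphi])>0 .
\]
\end{enumerate}
\end{corollary}

\begin{remark}
For a sum of solitons of masses $m_j$ one has $\Tr\Gamma^{(1)}=\sum_jm_j^2$. Part 1 thus says that a macroscopic fraction of the gas ends up in ground state condensates. Part 2 applies to every stationary solution of \eqref{Hartree} that does not minimize the energy, even a dynamically stable one. For such a solution the Hartree approximation cannot hold for all times, not even modulo translations and phases.
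\end{remark}

\begin{remark}
We state the limits of these results. The proof gives no bound on $T_N$. It says nothing about an individual perturbation such as $w=0$, although $w$ can be arbitrarily small. Finally, we let $t\to\infty$ first, so Theorem \ref{thm:sol} does not imply the soliton resolution conjecture for \eqref{Hartree}.
\end{remark}

\section{Proofs}

We begin with four lemmas that contain the main work. They are proved in Section \ref{sec:lemmas}.

In the first three, $n\ge5$ is fixed, $\lambda$ is absorbed into $v$, and $H=H_n=-\Delta+V$. Eigenvalues refer to symmetric eigenfunctions. We write $\jX=(1+|X|^2)^{1/2}$ and $\|u\|_s=\|\jX^su\|$. The corresponding weighted spaces are $L^2_s$ and $H^2_s$, their intersections over $s$ are $L^2_\infty$ and $H^2_\infty$, and $L^2_{-\infty}=\bigcup_sL^2_s$. The \emph{collision planes} are the sets $\{x_i=x_j\}$. Let
\[
D=X\cdot\nabla+\tfrac12\dim\bX,\qquad B=[H,D]=-2\Delta-X\cdot\nabla V .
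\]
We call $E\in\R$ \emph{regular} if there are $c,C>0$ such that for all symmetric $u\in H^2$
\begin{equation}\label{M}
\langle u,Bu\rangle\ge c\|u\|^2-C\|(H-E)u\|^2-C\|u\|_{-1}^2 .
\end{equation}
We shall see that the eigenspace $\cK$ of a regular eigenvalue is a finite-dimensional subspace of $H^2_\infty$. Let $P$ be the projector onto $\cK$. A \emph{scattering solution} is a symmetric $\Phi\in L^2_{-\infty}$ that is orthogonal to $\cK$ and to $(H-E)H^2_\infty$. By elliptic regularity, eigenfunctions and scattering solutions are smooth off the collision planes.

A regular eigenvalue is called \emph{persistent} if its perturbation series can be solved to all orders, in the following sense. Let $\psi\in\cK$ be normalized. Let $(w_\alpha)$ be any finite family of complex radial Schwartz functions, and $W_\alpha=\sum_{i<j}w_\alpha(x_i-x_j)$. Then, with $\psi_\emptyset=\psi$, for all non-empty index sets $S$ there are numbers $E_S$ and symmetric $\psi_S\in H^2_\infty\cap\cK^\perp$ such that
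\begin{equation}\label{rec}
(H-E)\psi_S=-\sum_{\alpha\in S}W_\alpha\psi_{S\setminus\alpha}+\sum_{\emptyset\ne T\subset S}E_T\psi_{S\setminus T}.
\end{equation}
Necessarily $E_S=\sum_{\alpha\in S}\langle\psi,W_\alpha\psi_{S\setminus\alpha}\rangle$.

\begin{lemma}\label{lem:generic}
For generic $w$, all eigenvalues of $H$ are regular and persistent.
\end{lemma}

\begin{lemma}\label{lem:golden}
Let $E$ be a regular and persistent eigenvalue. For all $\psi\in\cK$, all scattering solutions $\Phi$ and all $Y$ off the collision planes,
\begin{equation}\label{orth}
\int_{O(3)}\overline{\Phi(gY)}\,\psi(gY)\,dg=0 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:beam}
Let $E>E_{n-3}$ be a regular eigenvalue and $0\ne\psi\in\cK$. Then \eqref{orth} fails for some scattering solution $\Phi$ and some $Y$ off the collision planes.
\end{lemma}

In the last lemma $\lambda=\lambda_N$, and $\widetilde H_n$ denotes $H_n$ plus the kinetic energy of the center of mass.

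\begin{lemma}\label{lem:mf}
Let $0<m\le1$.
\begin{enumerate}
\item If $\|u_l\|^2\to m$, $\cE(u_l)\to e(m)$ and $u_l\rightharpoonup u$, then $u\in\cM_m\cup\{0\}$.
\item Let $n/N\to m$, and let $\chi_N\in L^2_{\rm sym}(\R^{3n})$ be normalized with $\langle\chi_N,\widetilde H_n\chi_N\rangle\le E_n+o(N)$. There is a probability measure $\mu$ on $\cM_m\cup\{0\}$ such that, along a subsequence and for all $k$,
\[
m^{k+1}\,\Gamma^{(k)}_{\chi_N}\overset{*}{\rightharpoonup}\int\Gamma^{(k)}[Q]\,d\mu(Q).
\]
If $e(m)<0$, then $\mu(\{0\})=0$ and the convergence holds in trace norm.
\end{enumerate}
\end{lemma}

\subsection{Proofs of Theorems \ref{thm:spec}, \ref{thm:norm}, \ref{thm:sol} and of Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
For generic $w$ every eigenvalue satisfies the hypothesis of Lemma \ref{lem:golden}, by Lemma \ref{lem:generic}. By Lemma \ref{lem:beam} it cannot exceed $E_{n-3}$.
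\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
The potential $v$ is the sum of a compactly supported $L^2$-function and a smooth function whose derivatives of order $|\nu|$ are $O(|x|^{-1-|\nu|})$. For such potentials, Derezi\'nski's theorem \cite{Der} (see also \cite[Chapter 6]{DG}) states the following. The wave operators
\[
\Omega_a=\operatorname*{s-lim}_{t\to\infty}e^{itH^N}e^{-itH^a}U_a(t)
\]
exist on $\mathcal H_{\rm pp}(H^a)\otimes L^2(\R^{3|a|})$ and are isometric. Their ranges are orthogonal and span $L^2(\R^{3N})$, where the partition with a single cluster is included.

Put $\Psi_a=\Omega_a^*\Psi$. Since $\Omega_a$ commutes with the permutations inside the clusters, $\Psi_a$ is symmetric in each cluster. The point spectral subspace of $H^a$ is the tensor product of those of the clusters. This gives \eqref{AC}.

Since $\lambda_N(n-1)\le1$, we have
\begin{equation}\label{one}
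-\Delta_1+\lambda_N\sum_{j=2}^nv(x_1-x_j)\ge-C_v .
\end{equation}
Hence $E_n\ge E_{n-1}-C_v$, and \eqref{cold} follows from Theorem \ref{thm:spec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sol}]
Let $A=A_l$ and $k=k_l$. Let $A_{i_0\dots i_k}$ denote $A$ acting on the variables $x_{i_1}-x_{i_0},\dots,x_{i_k}-x_{i_0}$, with $x_{i_0}$ and the remaining positions held fixed. Then $\Tr A\Gamma^{(k)}_\Psi$ is the average of $\langle\Psi,A_{i_0\dots i_k}\Psi\rangle$ over the $(N)_{k+1}$ tuples of distinct indices. The operator $A_{i_0\dots i_k}$ vanishes unless its $k+1$ particles are within a bounded distance of each other, and it moves them by a bounded distance.

Fix $N$ and $\Psi$. In the term of \eqref{AC} with index $a$, the distances inside the clusters remain bounded in probability. The distances between different clusters grow linearly, because the distribution of the velocities is absolutely continuous. So cross terms between different partitions vanish as $t\to\infty$, and only tuples inside a single cluster contribute. We obtain
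\begin{equation}\label{clusters}
\Gamma^{(k)}_{e^{-itH^N}\Psi}-\sum_a\|\Psi_a\|^2\sum_{I\in a}\frac{(n_I)_{k+1}}{(N)_{k+1}}\,\Gamma^{(k)}_{a,I,t}\ \overset{*}{\rightharpoonup}\ 0 .
\end{equation}
Here $\Gamma_{a,I,t}$ is the sequence belonging to the normalized reduced state of the cluster $I$, which is a density matrix on $\cB_{n_I}\otimes L^2(\R^3)$.

The operators $A_{i_0\dots i_k}$ commute with the total momentum of the cluster. Decomposing with respect to this momentum, we see that $\Gamma_{a,I,t}$ is an average of boosts, by $e^{i\xi\cdot x}$, of sequences that belong to vectors $\psi\in\cB_{n_I}$ at total momentum zero. Each of the latter is a limit of sequences $\Gamma_{\psi\otimes f}$, where the center of mass wave function $f$ has kinetic energy tending to zero. Clusters with $n_I\le4$ contribute $O(1/N)$ to \eqref{clusters}.

By \eqref{cold} and the convexity of $\dist(\cdot,\cR)$, it now suffices to consider sequences of the form
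\begin{equation}\label{DN}
\sum_j\frac{(n_j)_{k+1}}{(N)_{k+1}}\,\Gamma^{(k)}_{\chi_j,\xi_j},\qquad\sum_jn_j\le N,\qquad\langle\chi_j,\widetilde H_{n_j}\chi_j\rangle\le E_{n_j}+3C_v+1,
\end{equation}
where $\Gamma_{\chi,\xi}$ is the boost of $\Gamma_\chi$ by $\xi$ and all data depend on $N$. We must show that all their limit points lie in $\cR$.

Order the $n_j$ decreasingly and pass to a subsequence such that $n_j/N\to m_j$ for all $j$. The terms with $j>J$ have total trace at most $\sum_{j>J}(n_j/N)^2\le1/J$. A term with $m_j=0$ tends to zero. If $m_j>0$, the kinetic energy per particle of $\chi_j$ is bounded. So the term tends weakly to zero if $|\xi_j|\to\infty$. Otherwise we may assume that $\xi_j$ converges. By Lemma \ref{lem:mf} the term then tends, along a subsequence, to $\int\Gamma[Q]d\mu_j(Q)$, where $\mu_j$ is a probability measure on the ground state solitons of mass $m_j$ and the function $0$. The sum of the first $J$ limits is the average of $\sum_{j\le J}\Gamma[Q_j]$ with respect to $\mu_1\otimes\dots\otimes\mu_J$. It belongs to $\cR$ since $\sum_jm_j\le1$. Now let $J\to\infty$.
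\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
1. Theorem \ref{thm:sol} provides $T_N$ such that $\Gamma\in\cR$. By energy conservation and Hardy's inequality, $\Tr(-\Delta\Gamma^{(1)}_{\Psi^N_t})\le C$ and $\Tr(v\Gamma^{(1)}_{\Psi^N_t})\le-2\eta$ for all $t$. Both bounds pass to the limit, since $v$ is form compact relative to $-\Delta$. Hardy's inequality then gives $2\eta\le|\Tr v\Gamma^{(1)}|\le C(\Tr\Gamma^{(1)})^{1/2}$.

2. The set $\mathcal G$ of ground state solitons together with $0$ is weakly compact. This follows from part 1 of Lemma \ref{lem:mf} and the fact that minimizers are bounded in $H^1$. Hence every element of $\cR$ has the form $\int|u^{\otimes k}\rangle\langle u^{\otimes k}|d\mu(u)$ with a probability measure $\mu$ on $\mathcal G$. Such a representation is unique up to phases \cite[Section 2]{LNR}, and for $\Gamma[\varphi]$ the measure lives on the translates of $\varphi$. So $\Gamma[\varphi]\notin\cR$, and Theorem \ref{thm:sol} gives the claim.
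\end{proof}

\subsection{Preliminaries for the proofs of the lemmas}

We need three tools: a weighted estimate, a fact about stresses, and an approximate inverse of $H-E$ on oscillating functions.

For a partition $a$ of $\{1,\dots,n\}$ we write $\bX=\bX^a\oplus\bX_a$. Here $\bX_a$ consists of the configurations in which every cluster is collapsed to a point, and $H^a$ acts on $L^2(\bX^a)$. The \emph{thresholds} are the eigenvalues of the $H^a$ with at least two clusters, regardless of symmetry. The proof of the next lemma adapts a computation of Froese and Herbst \cite{FH2}.

\begin{lemma}\label{lem:weight}
Every $E$ that is not a threshold is regular, and regularity is an open condition on $(w,E)$. If $E$ is regular, then for all symmetric $u\in H^2$ and $s=0,1,2,\dots$
\begin{equation}\label{apriori}
\|u\|_{H^2_s}\le C_s\big(\|(H-E)u\|_{s+1}+\|u\|_{-1}\big),
\end{equation}
with $C_s$ locally uniform in $(w,E)$. The space $\cK$ is finite-dimensional and contained in $H^2_\infty$. The image $\cI$ of the symmetric functions in $H^2_\infty$ under $H-E$ is closed in $L^2_\infty$. The inverse $G:\cI\to H^2_\infty\cap\cK^\perp$ satisfies $\|Gf\|_{H^2_s}\le C_s\|f\|_{s+1}$.
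\end{lemma}

\begin{proof}
Both $v$ and $x\cdot\nabla v$ are compact relative to $-\Delta$. If $E$ is not a threshold, the Mourre estimate \cite{PSS,FH1} gives an open interval $J\ni E$ and a compact operator $K$ with $1_J(H)B1_J(H)\ge c1_J(H)-K$. We have $\|(1-1_J(H))u\|_{H^2}\le C\|(H-E)u\|$, and $|\langle u,Ku\rangle|\le\varepsilon\|u\|^2+C_\varepsilon\|u\|^2_{-1}$ for every $\varepsilon>0$. This yields \eqref{M}. A small change of $(w,E)$ changes $B$ and $H-E$ by small bounded operators, so \eqref{M} persists with locally uniform constants.

Let $f=(H-E)u\in L^2_{s+1}$. For $0<\varepsilon<1$ put $\rho=(\jX/\langle\varepsilon X\rangle)^s$ and $\tilde u=\rho u$. Then $\nabla\rho=\rho\,\beta X$ with $\beta=s(1-\varepsilon^2)\jX^{-2}\langle\varepsilon X\rangle^{-2}\ge0$, and
\[
(H-E)\tilde u=\rho f-2\beta D\tilde u+q\tilde u .
\]
The function $q$ is real, and $|q|+|X\cdot\nabla q|\le C_s\jX^{-2}$ uniformly in $\varepsilon$. The right side lies in $L^2_1$. Hence the identity $\langle\tilde u,B\tilde u\rangle=2\operatorname{Re}\langle(H-E)\tilde u,D\tilde u\rangle$ extends from compactly supported functions to $\tilde u$. It gives
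\begin{align*}
\langle\tilde u,B\tilde u\rangle&=2\operatorname{Re}\langle\rho f,D\tilde u\rangle-4\|\beta^{1/2}D\tilde u\|^2-\langle\tilde u,(X\cdot\nabla q)\tilde u\rangle\\
&\le C\|f\|_{s+1}\|\tilde u\|_{H^1}+C\|u\|^2_{s-1}.
\end{align*}
We combine this with \eqref{M} and the elliptic bound $\|\tilde u\|_{H^2}\le C(\|(H-E)\tilde u\|+\|\tilde u\|)$. Letting $\varepsilon\to0$, we find $\|u\|_{H^2_s}\le C(\|f\|_{s+1}+\|u\|_{H^1_{s-1}})$. The elliptic bound also gives $\|u\|_{H^1_{-1}}\le C(\|f\|+\|u\|_{-1})$. Thus \eqref{apriori} follows by induction on $s$.

The statements on $\cK$ follow from \eqref{apriori} and Rellich's theorem. For $u\perp\cK$ we have $\|u\|_{-1}\le C\|(H-E)u\|_1$. Otherwise there would be $u_l\perp\cK$ with $\|u_l\|_{-1}=1$ and $\|(H-E)u_l\|_1\to0$. By \eqref{apriori} with $s=0$, a subsequence would converge weakly in $H^2$ to a non-zero element of $\cK\cap\cK^\perp$. The bound on $G$ and the closedness of $\cI$ follow.
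\end{proof}

From now on $\alpha$ runs through the $M=n(n-1)/2$ pairs $\{i,j\}$, and $s_\alpha(X)=|x_i-x_j|^2$. A \emph{stress} of $Y\in\bX$ is a vector $\theta\in\R^M$ with $\sum_\alpha\theta_\alpha\nabla s_\alpha(Y)=0$. A \emph{placement} of a set $S$ of pairs is an arbitrary map $\sigma$ from $S$ to the set of all pairs.

\begin{lemma}\label{lem:stress}
Almost every $Y\in\bX$ has the following properties.
\begin{enumerate}
\item The points of $Y$ span $\R^3$, and the $s_\alpha(Y)$ are positive and distinct. The common kernel of the differentials $ds_\alpha(Y)$ is the tangent space of $O(3)Y$.
\item If the numbers $s_\alpha(X)$ are a rearrangement of the $s_\alpha(Y)$, then $X$ is obtained from $Y$ by an orthogonal map and a permutation.
\item There is a stress $\theta$ of $Y$ such that, for every non-empty proper subset $S$ of the pairs and every placement $\sigma$ of $S$, the system
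\begin{equation}\label{equil}
s_{\sigma(\alpha)}(X)=s_\alpha(Y)\quad(\alpha\in S),\qquad\sum_{\alpha\in S}\theta_\alpha\nabla s_{\sigma(\alpha)}(X)=0
\end{equation}
has no solution $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the open set of configurations in which any four points are affinely independent. View $Y\in\mathcal Y$ as a $3\times n$ matrix of rank three. All $ds_\alpha(Y)$ vanish on $\dot Y\in\bX$ if and only if $Y^T\dot Y+\dot Y^TY=0$. This means $\dot Y=AY$ with $A$ antisymmetric, which proves 1.

Property 2 is the theorem of Boutin and Kemper \cite{BK}. It states that for $n\ge d+2$, all configurations of $n$ points in $\R^d$ outside the zero set of a non-zero polynomial are determined by their unlabeled distances, up to isometries and permutations.

By 1, the pairs $(Y,\theta)$ with $Y\in\mathcal Y$ and $\theta$ a stress form a smooth vector bundle $\mathcal N$ over $\mathcal Y$. Fix $S$ and $\sigma$. The triples $(Y,\theta,X)$ with $(Y,\theta)\in\mathcal N$ that solve \eqref{equil} form a semialgebraic set, hence a finite union of smooth manifolds. By Sard's theorem, almost every $(Y,\theta)$ is a regular value of the projections of these manifolds to $\mathcal N$. Suppose that such a point has a preimage $(Y,\theta,X)$. Then every $\dot Y$ lifts to a tangent vector $(\dot Y,\dot\theta,\dot X)$, and
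\[
\sum_{\alpha\in S}\theta_\alpha\,ds_\alpha(Y)\dot Y=\sum_{\alpha\in S}\theta_\alpha\,ds_{\sigma(\alpha)}(X)\dot X=0 .
\]
So the restriction $\theta1_S$ is again a stress of $Y$. It remains to show that this condition defines a proper subspace in each fiber of $\mathcal N$.

Choose five points of $Y$ that contain a pair in $S$ and a pair not in $S$. Up to a factor they have a unique affine relation, $\sum c_iy_i=0$ and $\sum c_i=0$, and all $c_i$ are non-zero. Then $\theta_{ij}=c_ic_j$ is a stress supported on these five points. For any stress $\theta'$ supported there, the condition $\sum_j\theta'_{ij}(y_i-y_j)=0$ forces $\theta'_{ij}=b_ic_j$ with some numbers $b_i$. By symmetry of $\theta'$, it vanishes identically as soon as it vanishes on one of the ten pairs. Hence $\theta1_S$ is not a stress. Fubini's theorem gives 3.
\end{proof}

Eigenfunctions are not smooth across the collision planes, but they are smooth along them. Let $\cZ$ be the set of real $C_b^\infty$ vector fields on $\bX$ that are tangent to all collision planes. Let $\cA$ be the set of families $b=b(\Lambda)$, defined for large $\Lambda$ and not necessarily symmetric, such that
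\[
\sup_\Lambda\|Z_1\cdots Z_kb\|_s<\infty\qquad\text{for all }k,s\text{ and }Z_1,\dots,Z_k\in\cZ .
\]
Off the collision planes such families are locally bounded in $C^\infty$. An error $O(\Lambda^{-\infty})$ in $L^2_\infty$ or $H^2_\infty$ is one that decays faster than every power of $\Lambda$ in every weighted norm.

\begin{lemma}\label{lem:param}
If $E$ is regular, then $\cK\subset\cA$. Moreover, let $\phi\in C_b^\infty$ be real and $Z\in\cZ$. Let $K\subset K'$ be closed sets with $\dist(K,\bX\setminus K')>0$ and $Z\phi\ge c>0$ on $K'$. For every $b\in\cA$ supported in $K$ there is $b'\in\cA$ supported in $K'$, with $b'(\Lambda)\in H^2_\infty$, such that
\begin{equation}\label{param}
(H-E)\,e^{i\Lambda\phi}b'=\Lambda^2e^{i\Lambda\phi}b+O(\Lambda^{-\infty})\quad\text{in }L^2_\infty .
\end{equation}
Off the collision planes, $|\nabla\phi|^2b'-b\to0$ locally uniformly as $\Lambda\to\infty$.
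\end{lemma}

\begin{proof}
Call a function of \emph{Coulomb type} if it is a finite sum of products of a $C_b^\infty$ function and a function $q(x_i-x_j)$, where $q$ satisfies \eqref{symbol}. By Hardy's inequality, multiplication by such a function is bounded from $H^1$ to $L^2$. For $Z'\in\cZ$ we have $Z'_i-Z'_j=A(X)(x_i-x_j)$ with a matrix $A\in C^\infty_b$. Hence $Z'$ preserves the Coulomb type. So all iterated commutators of $H$ with elements of $\cZ$ are bounded from $H^2_s$ to $L^2_s$.

Let $\psi\in\cK$, and suppose that all its $\cZ$-derivatives of order less than $k$ are in $H^2_\infty$. A derivative $u$ of order $k$ is then in $H^1_\infty$. Off the collision planes, $(H-E)u$ equals a sum of commutator terms, which lie in $L^2_\infty$. The planes have codimension three, so test functions supported off them are dense in $H^1$. Thus the equation holds everywhere, and $u\in H^2_\infty$. By induction, $\psi\in\cA$.

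Now put $h=1/\Lambda$ and $p=-i\nabla$. Choose $0\le\chi\in C_c^\infty(\bX)$ with $\chi(0)=1$, supported in $\{|\xi|\le c/(2\|Z\|_\infty)\}$. Set
\[
L=e^{-i\Lambda\phi}\big(h^2(H-E)+\chi(hp)\big)e^{i\Lambda\phi}=(hp+\nabla\phi)^2+h^2(V-E)+L_0 .
\]
We have $\xi^2+\chi(\xi)\ge c'(1+\xi^2)$, and $h^2V$ is $O(h)$ relative to $1+h^2p^2$. Hence, for small $h$, the inverse $L^{-1}$ is uniformly bounded from $L^2_s$ to $H^2_{s,h}$, the weighted Sobolev space defined with the derivatives $hp$. The operator $L$ is a sum of terms of three kinds:
\begin{enumerate}
\item[(i)] operators $f\,(hp)^\nu$ with $|\nu|\le2$ and $f$ bounded in $C_b^\infty$,
\item[(ii)] $h^2$ times functions of Coulomb type,
\item[(iii)] operators with kernel $h^{-\dim\bX}k(X,(X-X')/h)$, where $k$ is $C_b^\infty$ in the first variable and Schwartz in the second, uniformly in $h$.
\end{enumerate}
Indeed, $L_0$ is of the third kind with $k(X,z)=\check\chi(z)e^{i(\phi(X-hz)-\phi(X))/h}$. Sums of such terms are uniformly bounded from $H^2_{s,h}$ to $L^2_s$. Their class is stable under commutators with $\cZ$ and with $\Lambda\zeta$ for $\zeta\in C_b^\infty$.

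Let $b''=L^{-1}b$. Let each of $T_1,\dots,T_k$ be either an element of $\cZ$ or of the form $\Lambda\zeta$ with $\zeta=0$ on $K$. Then $T_1\cdots T_kb$ is bounded in $L^2_s$. By the induction used for $\psi$, the family $T_1\cdots T_kb''$ is bounded in $H^2_{s,h}$. Thus $b''\in\cA$, and $b''=O(\Lambda^{-\infty})$ in $H^2_\infty$ at any fixed positive distance from $K$. Let $b'$ be $b''$ times a $C_b^\infty$ cutoff that is supported in $K'$ and equals one within a fixed distance of $K$. Then $Lb'=b+O(\Lambda^{-\infty})$.

For $\xi\in\supp\chi$ we have $Z(\phi-\xi\cdot X)\ge c/2$ on $K'$. Repeated integration by parts with $Z$ shows that the Fourier transform of $e^{i\Lambda\phi}b'$ is $O(\Lambda^{-\infty})$ on $\Lambda\supp\chi$, together with all derivatives. So $L_0b'=O(\Lambda^{-\infty})$, and \eqref{param} follows. Off the collision planes, \eqref{param} gives $|\nabla\phi|^2b'-b=O(h)$ in $L^2_{\rm loc}$. The local $C^\infty$ bounds make this convergence locally uniform.
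\end{proof}

\subsection{Proofs of Lemmas \ref{lem:generic}, \ref{lem:golden}, \ref{lem:beam} and \ref{lem:mf}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:generic}]
Fix a sequence $(w_j)$ with dense span in $\cV$. For a closed set $F\subset\cV$, let $F^*$ be the set of $w\in F$ such that, for every $J$, the origin is a Lebesgue density point of
\[
F_{w,J}=\Big\{\varepsilon\in\R^J:w+\sum_{j\le J}\varepsilon_jw_j\in F\Big\}.
\]
The set $F\setminus F^*$ lies in the boundary of $F$, so it is nowhere dense. It also has probability zero for the random series of Definition \ref{def:generic}. To see this, condition on $(\xi_j)_{j>J}$ and apply Lebesgue's density theorem for each $J$. It therefore suffices to find countably many closed sets $F$ such that the claim holds outside the union of the sets $F\setminus F^*$.

\emph{Step 1: thresholds.} Fix a partition $a$ with at least two clusters, an integer $l$, and a small $\delta$ depending only on $n$. Take unit vectors $f\in C_c^\infty(\bX)$ and $f_a\in C_c^\infty(\bX^a)$ from countable dense sets. Let $F$ be the set of $w$ for which $H$ and $H^a$ have a common eigenvalue $E\in[-l,l]$ with eigenfunctions satisfying $\|\psi-f\|\le\delta$ and $\|\psi_a-f_a\|\le\delta$. By weak compactness $F$ is closed. These countably many sets contain every $w$ for which an eigenvalue is a threshold.

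Choose $\tilde w$ in the span of the $w_j$ with $|\tilde w|\le2$ and $|\tilde w-1|\le\delta$ on a large ball. The ball should contain all differences $x_i-x_j$ that occur on the supports of $f$ and $f_a$. Suppose that $w$ and $w+\varepsilon\tilde w$ both lie in $F$, with $\varepsilon\ne0$. Mark the data of the second by a prime. Then
\[
\frac{E'-E}\varepsilon=\frac{\langle\psi',\sum_{i<j}\tilde w(x_i-x_j)\psi\rangle}{\langle\psi',\psi\rangle}=M+O(\delta).
\]
The same computation for $H^a$ gives $M_a+O(\delta)$, where $M_a<M$ is the number of pairs inside clusters. This is impossible for small $\delta$. So $F$ meets every line parallel to $\tilde w$ at most once, and $F^*=\emptyset$. By Lemma \ref{lem:weight}, all eigenvalues are regular for generic $w$.

\emph{Step 2: constant multiplicity.} Let $E_0$ be a regular eigenvalue of multiplicity $d$ for some $w^0\in\cV$. By \eqref{apriori}, the normalized eigenfunctions for nearby $(w,E)$ are bounded in $H^2_\infty$, hence relatively compact in $L^2$. Consequently $(w^0,E_0)$ has a closed neighborhood $\mathcal U\times\mathcal J$ of regular pairs such that, for $w\in\mathcal U$, the eigenvalues in $\mathcal J$ have total multiplicity at most $d$. Let $F$ be the set of $w\in\mathcal U$ for which there is an eigenvalue $E(w)\in\mathcal J$ of multiplicity $d$. By the same compactness, $F$ is closed and $E(w)$ is continuous on $F$. Since $\cV\times\R$ is separable, countably many such neighborhoods cover all regular eigenvalues of multiplicity $d$. It remains to show that $E=E(w)$ is persistent for $w\in F^*$.

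\emph{Step 3: Taylor expansion.} Fix $J$ and a normalized $\psi\in\cK$. For $\varepsilon\in F_{w,J}$ let $H+W_\varepsilon$ be the perturbed operator and $E_\varepsilon$ its eigenvalue in $\mathcal J$. By compactness, the restriction of $P$ to the perturbed eigenspace approaches an isometry as $\varepsilon\to0$. The dimensions agree, so there is an eigenfunction $\psi_\varepsilon$ with $P\psi_\varepsilon=\psi$, and it is bounded in $H^2_\infty$. We have
\[
E_\varepsilon-E=\langle\psi,W_\varepsilon\psi_\varepsilon\rangle,\qquad\psi_\varepsilon-\psi=Gf_\varepsilon,\qquad f_\varepsilon=(E_\varepsilon-E-W_\varepsilon)\psi_\varepsilon\in\cI .
\]
Suppose that $\psi_\varepsilon$ equals a polynomial of degree less than $k$ up to $O(|\varepsilon|^k)$ in $H^2_\infty$. This is true for $k=0$. Then $f_\varepsilon$ equals a polynomial of degree at most $k$ up to $O(|\varepsilon|^{k+1})$ in $L^2_\infty$. A scalar polynomial of degree at most $k$ vanishes if it is $O(|\varepsilon|^{k+1})$ on a set of density one at the origin. Testing with functionals that annihilate the closed subspace $\cI$, we see that all coefficients lie in $\cI$. Applying $G$ proves the hypothesis for $k+1$.

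We obtain formal power series that solve $(H+W_\varepsilon-E_\varepsilon)\psi_\varepsilon=0$. Substitute complex linear forms in new variables for $\varepsilon$, and take the multilinear coefficients. This solves \eqref{rec} whenever the $w_\alpha$ lie in the complex span of the $w_j$. The general case follows by continuity and induction on $S$, because $\cI$ is closed and $G$ is continuous.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:golden}]
By continuity it is enough to treat $Y$ as in Lemma \ref{lem:stress}. Let $\theta$ be the stress given there, and let $\psi$ be normalized.

\emph{Step 1: phases.} Choose real $\phi_\alpha\in C_c^\infty(\R)$ with $\phi_\alpha(r)=\theta_\alpha r+C_0r^2/2$ near $r=0$. For a placement $\sigma$ of $S$ set
\begin{align*}
\phi_\sigma(X)&=\sum_{\alpha\in S}\phi_\alpha\big(s_{\sigma(\alpha)}(X)-s_\alpha(Y)\big),\\
K_\sigma(\delta)&=\big\{X:|s_{\sigma(\alpha)}(X)-s_\alpha(Y)|\le\delta\text{ for all }\alpha\in S\big\}.
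\end{align*}
For the identical placement of all pairs, $\phi_{\rm id}$ vanishes to second order on $O(3)Y$, because $\theta$ is a stress. Its Hessian at $Y$ is $\sum_\alpha\theta_\alpha d^2s_\alpha+C_0\sum_\alpha(ds_\alpha)^2$. By part 1 of Lemma \ref{lem:stress} we can fix $C_0$ so large that this is positive definite on the normal space of the orbit.

For a placement $\sigma$ of a non-empty proper subset, let $Z_\sigma$ be the projection onto $\bX$ of the vector field with components $\sum_ke^{-|x_i-x_k|^2}\nabla_k\phi_\sigma$, $i=1,\dots,n$. Two components agree where the two particles coincide, so $Z_\sigma\in\cZ$. Moreover,
\[
Z_\sigma\phi_\sigma=\sum_{i,k}e^{-|x_i-x_k|^2}\nabla_i\phi_\sigma\cdot\nabla_k\phi_\sigma=c\int_{\R^3}\Big|\sum_ke^{-2|x-x_k|^2}\nabla_k\phi_\sigma\Big|^2dx .
\]
We claim that for small $\delta$
\begin{equation}\label{nonstat}
Z_\sigma\phi_\sigma\ge c>0\quad\text{on }K_\sigma(2\delta).
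\end{equation}
If not, take configurations in $K_\sigma(2\delta)$, with $\delta\to0$, along which $Z_\sigma\phi_\sigma\to0$. Translate them so that a particle of one placed pair is at the origin. Along a subsequence each particle converges or escapes to infinity, and the two particles of a placed pair behave alike. Let $S'\subset S$ be the non-empty set of those $\alpha$ for which $\sigma(\alpha)$ converges. Gaussians with distinct centers are linearly independent. By Fatou's lemma, the limiting forces $\sum_{\alpha\in S'}\theta_\alpha\nabla_ks_{\sigma(\alpha)}$ therefore add up to zero at each occupied point of $\R^3$. Identifying coinciding particles, we obtain a placement of $S'$ that solves \eqref{equil}. This contradicts Lemma \ref{lem:stress}.

Now let $\sigma$ be a placement of all pairs. If $\sigma$ is not injective, then $K_\sigma(2\delta)$ is empty for small $\delta$, since the $s_\alpha(Y)$ are distinct. Otherwise $K_\sigma(2\delta)$ is compact and shrinks to $K_\sigma(0)$ as $\delta\to0$. By part 2 of Lemma \ref{lem:stress}, $K_\sigma(0)$ is empty unless $\sigma$ is induced by a permutation $\pi$ of the particles, in which case it equals $O(3)\pi Y$. We fix $\delta$ so small that \eqref{nonstat} holds, that only these $n!$ sets $K_\sigma(2\delta)$ are non-empty, and that they contain no collisions and no critical points of $\phi_\sigma$ other than $O(3)\pi Y$.

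Choose $\eta\in C_c^\infty((-\delta,\delta))$ with $\eta(0)=1$. We apply persistence to the $M$ radial functions
\[
w_\alpha(x)=\eta\big(|x|^2-s_\alpha(Y)\big)\,e^{i\Lambda\phi_\alpha(|x|^2-s_\alpha(Y))}.
\]
They are bounded uniformly in $\Lambda$. By the continuity of $G$, so are the $\psi_S$ in $H^2_\infty$.

\emph{Step 2: proper subsets.} Fix $\delta=\delta_0<\delta_1<\dots<\delta_M=2\delta$. We claim that for every non-empty proper subset $S$
\begin{equation}\label{WKB}
E_S=O(\Lambda^{-\infty}),\qquad\psi_S=\Lambda^{-2|S|}\sum_\sigma e^{i\Lambda\phi_\sigma}b_\sigma+O(\Lambda^{-\infty})\quad\text{in }H^2_\infty .
\end{equation}
The sum is over the placements of $S$, and $b_\sigma\in\cA$ is supported in $K_\sigma(\delta_{|S|})$. For the empty placement put $b_\emptyset=\psi\in\cA$. Suppose that \eqref{WKB} holds for all smaller sets. Then
\begin{equation}\label{source}
\begin{split}
-\sum_{\alpha\in S}W_\alpha\psi_{S\setminus\alpha}&=\Lambda^{2-2|S|}\sum_\sigma e^{i\Lambda\phi_\sigma}\tilde b_\sigma+O(\Lambda^{-\infty}),\\
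\tilde b_\sigma&=-\sum_{\alpha\in S}\eta\big(s_{\sigma(\alpha)}-s_\alpha(Y)\big)\,b_{\sigma|_{S\setminus\alpha}} .
\end{split}
\end{equation}
The family $\tilde b_\sigma\in\cA$ is supported in $K_\sigma(\delta_{|S|-1})$. By \eqref{nonstat} and integration by parts with $Z_\sigma$, we have
\begin{equation}\label{small}
\langle\psi',e^{i\Lambda\phi_\sigma}b\rangle=O(\Lambda^{-\infty})\quad\text{for }\psi'\in\cK\text{ and }b\in\cA\text{ supported in }K_\sigma(2\delta).
\end{equation}
In particular $E_S=O(\Lambda^{-\infty})$.

Let $b_\sigma$ be the family that Lemma \ref{lem:param} associates with $\tilde b_\sigma$, and put $u=\Lambda^{-2|S|}\sum_\sigma e^{i\Lambda\phi_\sigma}b_\sigma$. Averaging over permutations, we may choose the $b_\sigma$ covariantly, so that $u$ is symmetric. By \eqref{rec}, \eqref{source} and \eqref{param}, $(H-E)(\psi_S-u)=O(\Lambda^{-\infty})$. By \eqref{small}, $Pu=O(\Lambda^{-\infty})$. The continuity of $G$ now gives \eqref{WKB}.

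Suppose that $\sigma$ is the restriction of the placement induced by a permutation $\pi$. Then the last statement of Lemma \ref{lem:param} shows that $b_\sigma\to(-1)^{|S|}c_S\psi$ on $O(3)\pi Y$, where
\[
c_\emptyset=1,\qquad c_S=\Big|\sum_{\alpha\in S}\theta_\alpha\nabla s_\alpha(Y)\Big|^{-2}\sum_{\alpha\in S}c_{S\setminus\alpha}.
\]
All these numbers are positive, so the different orderings of the perturbations cannot cancel.

\emph{Step 3: all pairs.} Let $S$ be the set of all pairs, and take the scalar product of \eqref{rec} with $\Phi$. The left side and the term $E_S\psi$ drop out. The other terms containing some $E_T$ are $O(\Lambda^{-\infty})$. Formula \eqref{source} remains valid, so
\[
\sum_\sigma\int_\bX\overline\Phi\,e^{i\Lambda\phi_\sigma}\,\tilde b_\sigma=O(\Lambda^{-\infty}).
\]
Only the $n!$ placements induced by permutations contribute. Their amplitudes are bounded in $C^\infty$ and have compact support. Their phases have the single non-degenerate critical manifold $O(3)\pi Y$, of codimension $3n-6$. On this manifold $\tilde b_\sigma\to(-1)^M\big(\sum_\alpha c_{S\setminus\alpha}\big)\psi$, and the transversal Hessian is constant up to rotations. Since $\Phi$ and $\psi$ are symmetric, all $n!$ terms have the same leading asymptotics. The method of stationary phase gives, with a constant $c'\ne0$,
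\[
\Lambda^{-(3n-6)/2}\Big(c'\int_{O(3)}\overline{\Phi(gY)}\,\psi(gY)\,dg+o(1)\Big)=O(\Lambda^{-\infty}).
\]
This proves \eqref{orth}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:beam}]
We construct scattering solutions in which well separated clusters pass each other at a large distance $1/h$, with prescribed angular dependence.

\emph{Step 1: the channel.} We apply the HVZ theorem repeatedly. It shows that $n-3$ particles can be divided into clusters whose ground state energies add up to $E_{n-3}$, each cluster being a single particle or having an isolated ground state. Adding three single particles, we get a partition $a$ with at least four clusters. Let $\psi_a\in H^2_\infty(\bX^a)$ be the product of the normalized ground states. It is positive, and invariant under $O(3)$ and under permutations inside the clusters. With $\kappa=(E-E_{n-3})^{1/2}$ and the intercluster potential $V_a$,
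\[
H-E=(H^a-E_{n-3})+(-\Delta_{\bX_a}-\kappa^2)+V_a .
\]

\emph{Step 2: the trajectories.} Choose $y^0\in\bX_a$ such that the positions of the clusters span $\R^3$ and have distinct non-zero distances. Then $O(3)$ acts freely near $y^0$. Also, a permutation that exchanges clusters moves $y^0$ off its orbit.

Let $\mathsf I=\sum_iy_i^0(y_i^0)^T$. For a symmetric traceless $3\times3$ matrix $\mathsf S$ define $\omega\in\bX_a$ by $\omega_i=\mathsf S\mathsf I^{-1}y^0_i$. Since $\sum_i\omega_i(y_i^0)^T=\mathsf S$, the vector $\omega$ is orthogonal to $y^0$ and to the orbit $O(3)y^0$. For $x\ne0$ the map $\mathsf S\mapsto\mathsf Sx$ is onto $\R^3$. So we can choose $\mathsf S$ such that $|\omega|=1$ and such that $\omega_i-\omega_j$ and $y^0_i-y^0_j$ are linearly independent for all $i,j$ in different clusters.

Take an invariant hypersurface through $y^0$ with normal $\omega$, and let $\ell$ be the signed distance from it. On a small invariant neighborhood $\Omega\subset\bX_a$ of the orbit, $\ell$ is smooth and invariant, with $|\nabla\ell|=1$ and $\nabla\ell(y^0)=\omega$. We choose $\Omega$ disjoint from its images under permutations that exchange clusters. There is a smooth map $\mathfrak g:\Omega\to O(3)$ with $\mathfrak g(gy)=g\mathfrak g(y)$ and $\nabla\ell\cdot\nabla\mathfrak g=0$. Indeed, one can define it on $\{\ell=0\}$ by means of a local slice and extend it along the normals.

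Fix a small $t_0>0$ and then $\varepsilon\ll t_0^2$. Let $\beta\ge0$ be smooth and invariant, with $\beta(y^0)>0$, and supported within distance $\varepsilon$ of the orbit. The trajectories $y+2\kappa t\nabla\ell(y)$ with $y\in\supp\beta$ have three properties:
\begin{enumerate}
\item[(a)] for all $t\in\R$, different clusters keep a distance at least $c$,
\item[(b)] for $|t|\le t_0$ they stay in $\Omega$,
\item[(c)] for $|t|\ge t_0$ they stay at a positive distance from the ball $\mathsf B=\{|y|\le|y^0|+\varepsilon\}$.
\end{enumerate}
Here (a) follows from the linear independence and (c) from $\omega\perp y^0$.

\emph{Step 3: quasimodes on $\bX_a$.} Let $\mathcal L\subset L^2(O(3))$ be the span of the matrix coefficients of the representation of $O(3)$ on $\cK$. It is finite-dimensional and invariant under right translations, and it contains all functions $g\mapsto\psi(gX)$. Let $(f_j)$ be an orthonormal basis of $\mathcal L$.

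Fix a large number $T$. In the rest of the proof, $c$ and $C$ do not depend on $T$, whereas the terms $O(\cdot)$ and $o(\cdot)$ as $h\to0$ may. By (a) there is an invariant cutoff $\zeta\in C_c^\infty(\bX_a)$ that equals one near the trajectories with $|t|\le2T$ and is supported where the clusters are separated. By \eqref{symbol}, the function $q_h(y)=h^{-1}\zeta(y)V_a(y/h)$ is bounded in $C_c^\infty$ as $h\to0$. Put
\[
P_h=-h^2\Delta-\kappa^2+hq_h,\qquad u_j(t)=e^{-itP_h/h}\big(e^{i\kappa\ell/h}f_j(\mathfrak g)\,\beta\big).
\]
We use two standard facts of semiclassical analysis, see \cite[Chapters 10 and 11]{Zw}. First, for $|t|\le2T$ the function $u_j(t)$ is $O(h^\infty)$ in every Sobolev norm outside any neighborhood of the set of trajectory points at time $t$. Second, for $|t|\le t_0$,
\begin{gather*}
u_j(t)=e^{i\kappa\ell/h}f_j(\mathfrak g)\,\beta_t+O(h)\quad\text{in }L^2,\\
\partial_t\beta_t+2\kappa\nabla\ell\cdot\nabla\beta_t+(\kappa\Delta\ell+iq_h)\beta_t=0,\qquad\beta_0=\beta .
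\end{gather*}
The factor $f_j(\mathfrak g)$ is unchanged because it is constant along the trajectories. The function $\beta_t$ is invariant.

Take $\chi\in C_c^\infty((-1,1))$ equal to one on $[-\frac12,\frac12]$, and set $\bar u_j=\int\chi(t/T)u_j(t)dt$. Then $P_h\bar u_j=-ihT^{-1}\int\chi'(t/T)u_j(t)dt$. By (c) and unitarity, $\langle u_j(t),u_j(t')\rangle=O(h^\infty)$ for $t_0\le|t-t'|\le2T$. Therefore
\begin{equation}\label{quasi}
\|P_h\bar u_j\|\le ChT^{-1/2}+o(h).
\end{equation}
Again by (c),
\begin{equation}\label{profile}
\bar u_j=e^{i\kappa\ell/h}f_j(\mathfrak g)\,\bar\beta+O(h)\quad\text{in }L^2(\mathsf B),\qquad\bar\beta=\int_{-t_0}^{t_0}\beta_t\,dt .
\end{equation}
For small $t_0$ the argument of $\beta_t$ stays in $[-1,1]$. Hence $|\bar\beta|\ge c$ on an invariant neighborhood $\Omega_0\subset\Omega\cap\mathsf B$ of the orbit that does not depend on $T$ or $h$.

\emph{Step 4: exact solutions.} Write $X=x+y/h$ with $x\in\bX^a$ and $y\in\bX_a$, and let $d_a=\dim\bX_a$. With a radial cutoff $\zeta_0$ equal to one near the origin, set
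\[
F_j(X)=h^{d_a/2}\,\psi_a(x)\,\zeta_0(h^{1/2}x)\,\zeta(y)\,\bar u_j(y).
\]
On the support of $F_j$ we have $|V_a(X)-V_a(y/h)|=O(h^2|x|)$. Both cutoffs produce errors $O(h^\infty)$. So \eqref{quasi} gives $\|(H-E)F_j\|\le ChT^{-1/2}+o(h)$. The function $F_j$ is invariant under permutations inside the clusters. Let $\Phi^0_j$ be the sum of its permuted copies over the cosets of this subgroup. It is symmetric and satisfies the same bound.

By Lemma \ref{lem:weight}, the functional $f\mapsto\langle(H-E)\Phi_j^0,Gf\rangle$ on $\cI$ is bounded by $C\|(H-E)\Phi_j^0\|\,\|f\|_1$. It is thus represented by a symmetric $\Phi^1_j$ with
\[
\|\Phi_j^1\|_{-1}\le ChT^{-1/2}+o(h).
\]
By construction $\Phi^0_j-\Phi_j^1$ is orthogonal to $(H-E)H^2_\infty$. Hence $\Phi_j=(1-P)(\Phi_j^0-\Phi_j^1)$ is a scattering solution.

Consider the invariant region $\mathcal W=\{x+y/h:|x|\le1,\ y\in\Omega_0\}$, on which $|X|$ is of order $1/h$. There $\Phi^1_j$ has $L^2$-norm at most $CT^{-1/2}+o(1)$, and the term containing $P$ is $O(h^\infty)$. Copies of $F_j$ that belong to another partition vanish on $\mathcal W$. Copies in which clusters are exchanged are $O(h)$ in $L^2(\mathcal W)$, by \eqref{profile} and the choice of $\Omega$. We conclude that on $\mathcal W$
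\begin{equation}\label{exact}
\Phi_j=h^{d_a/2}\psi_a(x)\,e^{i\kappa\ell(y)/h}\,\bar\beta(y)\,f_j(\mathfrak g(y))+r_j,\qquad\|r_j\|_{L^2(\mathcal W)}\le CT^{-1/2}+o(1).
\end{equation}

\emph{Step 5: conclusion.} Suppose that \eqref{orth} holds for all $\Phi_j$. Let $X\in\mathcal W$ lie off the collision planes, with $\psi(X)\ne0$. Then $g\mapsto\psi(gX)$ is a non-zero element of $\mathcal L$, and the functions $g\mapsto f_j(g\mathfrak g(y))$ form an orthonormal basis of $\mathcal L$. We insert \eqref{exact} into \eqref{orth}, apply the Cauchy--Schwarz inequality and sum the squares over $j$. This yields
\[
h^{d_a}|\psi_a(x)|^2|\bar\beta(y)|^2\le\sum_j\int_{O(3)}|r_j(gX)|^2dg .
\]
The complement of the collision planes is connected. By unique continuation, $\psi\ne0$ on a dense subset of it. Both sides of the inequality are continuous there, so it holds almost everywhere on $\mathcal W$. Integration over $\mathcal W$ gives $c\le C/T+o(1)$. This is false if we choose first $T$ large and then $h$ small.
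\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mf}]
1. The sequence is bounded in $H^1$, so $\cE(u_l)=\cE(u)+\cE(u_l-u)+o(1)$. Write $\|u\|^2=\vartheta m$. Since $e$ is continuous and subadditive, it follows that
\begin{equation}\label{split}
\cE(u)=e(\vartheta m)=e(m)-e((1-\vartheta)m).
\end{equation}
We show that \eqref{split} forces $\vartheta\in\{0,1\}$. For $0\le r\le1$ we have $\cE(\sqrt r\,u)\ge r^2\cE(u)$, and hence $e(rm)\ge r^2e(m)$. If $e(m)<0$ and $0<\vartheta<1$, this gives $e(\vartheta m)+e((1-\vartheta)m)>e(m)$, contradicting \eqref{split}. If $e(m)=0$ and $0<\vartheta<1$, then $\cE(u)=0$ with $u\ne0$. But then $\cE(\vartheta^{-1/2}u)<0=e(m)$, which is again impossible.

2. We use \cite[Theorem 1.1]{LNR} with no external potential and interaction $mv$. It states that the ground state energy per particle tends to $e(m)/m$. It also states that the reduced densities of any normalized states with energy $o(n)$ above the ground state converge weakly, along a subsequence, to $\int|u^{\otimes k}\rangle\langle u^{\otimes k}|d\mu(u)$. Here $\mu$ is a probability measure on the functions $u$ in the unit ball for which $\sqrt m\,u$ satisfies \eqref{split}. Our coupling constant differs from theirs by a factor $1+o(1)$. This changes energies by $o(N)$, because all states considered have kinetic energy $O(N)$.

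Form the functions $\Theta_z$ from $\chi_N$. By \eqref{one} and $E_n\le E_{n-1}$,
\[
\int\langle\Theta_z,(\widetilde H_{n-1}-E_{n-1})\Theta_z\rangle\,dz\le o(N).
\]
So the normalized $\Theta_z$ are approximate ground states, except for a set of $z$ of weight $o(1)$. By part 1, the set $\mathcal G_m=\{u:\sqrt m\,u\in\cM_m\cup\{0\}\}$ is weakly compact and contains all $u$ allowed above. The mixtures of product states over $\mathcal G_m$ thus form a compact convex set. Averaging over $z$, we obtain along a subsequence
\begin{equation}\label{deF}
\Gamma^{(k)}_{\chi_N}\overset{*}{\rightharpoonup}\int_{\mathcal G_m}|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu(u).
\end{equation}
Since the kinetic energies are bounded, the convergence holds in trace norm after localization to bounded sets.

Next we use that the reference particle is a typical one; this is a form of the mass transport principle \cite{AL}. Let $A=A_l$, $k=k_l$, and let $\zeta\in C_c^\infty(\R^3)$ be even. By symmetry, the operators $A_{1,2,\dots,k+1}\,\zeta(x_1-x_{k+2})$ and $A_{k+2,2,\dots,k+1}\,\zeta(x_1-x_{k+2})$ have the same expectation in $\chi_N$. Seen from particle $1$, both are bounded $(k+1)$-particle operators localized in a bounded set. So \eqref{deF} yields
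\[
\int\langle u,\zeta u\rangle\langle u^{\otimes k},Au^{\otimes k}\rangle\,d\mu(u)=\iint\zeta(z)|u(z)|^2\langle u_z^{\otimes k},Au_z^{\otimes k}\rangle\,dz\,d\mu(u).
\]
We let $\zeta\uparrow1$ and use $\|u\|\in\{0,1\}$. It follows that the limit in \eqref{deF} equals $\int\Gamma^{(k)}[u]d\mu(u)$. Since $m^{k+1}\Gamma^{(k)}[u]=\Gamma^{(k)}[\sqrt m\,u]$, this is the asserted convergence.

Finally, the energy per particle of $\chi_N$ is $\Tr(-\Delta+\frac m2v)\Gamma^{(1)}_{\chi_N}+o(1)$. The kinetic part is weakly lower semicontinuous, and we evaluate its limit with \eqref{deF}. The potential part converges, and we evaluate it with the second form of the limit. This gives
\[
\frac{e(m)}m\ge\int\frac{\cE(\sqrt m\,u)}m\,d\mu(u)=\mu(\{u\ne0\})\,\frac{e(m)}m .
\]
If $e(m)<0$, then $\mu(\{0\})=0$. In this case the limit in \eqref{deF} has trace one, so the convergence holds in trace norm.
\end{proof}

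\end{document}
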